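# Deligne's Lefschetz-type conjecture for local systems on curves, with arbitrary ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a smooth curve over $\mathbb F_q$. We count the irreducible $\ell$-adic local systems on $U_{\overline{\mathbb F}_q}$ of given rank and local monodromy that are fixed by the $k$-th power of Frobenius. We prove that their number is a finite sum $\sum m_\alpha\alpha^k$, with $m_\alpha\in\mathbb Z$ and $\alpha$ Weil integers. The same holds after division by the class number. Both statements were conjectured by Deligne. There is no restriction on the rank, the genus, the characteristic or the ramification, which may be wild. We also treat local systems with prescribed monodromy group, and we prove a sharp upper bound for the count.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbb F_q$. Let $S$ be a finite set of closed points and $U=X\setminus S$. A bar denotes base change to $\overline{\mathbb F}_q$, and $\mathrm{Fr}$ is the Frobenius endomorphism of $\bar X$. Local systems have coefficients in $\overline{\mathbb Q}_\ell$, where $\ell\nmid q$.

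A *ramification datum* of rank $n$ is a family $\mathfrak R=(R_x)_{x\in\bar S}$ of $n$-dimensional $\ell$-adic representations of the inertia groups $I_x$, with $\mathrm{Fr}^*R_{\mathrm{Fr}(x)}\cong R_x$. We consider two sets of isomorphism classes of irreducible local systems of rank $n$ on $\bar U$:

- $\mathcal E(\mathfrak R)$, those with local monodromy $\mathfrak R$;
- $\mathcal E(n,D)$, those whose Artin conductor equals a given effective divisor $D$ on $X$ supported in $S$.

Pullback by Frobenius permutes both sets. For a Frobenius-stable set $\mathcal E$, let $N_k(\mathcal E)$ be the number of fixed points of $\mathrm{Fr}^{*k}$.

A *Weil number* is an algebraic number all of whose conjugates have absolute value $q^{w/2}$, for one $w\in\mathbb Z$. A *Weil sequence* is a sequence $\sum m_\alpha\alpha^k$, $k\ge1$, where the sum is finite, $m_\alpha\in\mathbb Z$, and the $\alpha$ are Weil numbers. It is *of Lefschetz type* if the $\alpha$ are algebraic integers.

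### Background

Kontsevich [Ko] proposed that Frobenius acts on local systems like an algebraic dynamical system. Sun, Yang and Zuo [SYZ] obtained an actual dynamical system from the Higgs–de Rham flow. For $\mathbb P^1$ minus four points, they asked how its periodic points relate to $\ell$-adic local systems through Abe's companions [Ab]. Yang and Zuo [YZ] pursued this question, with a count of local systems as an input.

The general numerical prediction behind this picture is Deligne's conjecture [D2, 2.15(i)], usually stated for tame $\mathfrak R$: *the sequence $N_k(\mathcal E(\mathfrak R))$ is of Lefschetz type.* Deligne conjectured the same for its quotient by $|\mathrm{Pic}^0_X(\mathbb F_{q^k})|$ [D2, 6.3]. The first conjecture was known in the following cases.

- $S=\emptyset$: Drinfeld [Dr] in rank 2, and Yu [Y1] in every rank.
- Unipotent monodromy with one Jordan block at each point of $S$, when $|S|\ge2$: Deligne and Flicker [DF]. Flicker [Fl] treated rank 2 with $|S|=1$.
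- Tame semisimple monodromy in general position, a condition that excludes reducible local systems: Arinkin [D2, §3] in the split case, and Yu [Y2] in the regular case.
- Rank 2 with arbitrary tame monodromy, for odd $q$: Yu [Y3].

Yu also proved the second conjecture in the cases he treated. He remarks in [Y3] that certain wild cases are accessible, and mentions an unpublished note of Yun. The $p$-adic approach has produced the count in rank one [OS]. To my knowledge the conjectures were open for general tame data in every rank $n\ge3$, and for general wild data in every rank $n\ge2$.

### Results

**Theorem A.** *Let $\mathcal E$ be $\mathcal E(\mathfrak R)$ for any ramification datum, or $\mathcal E(n,D)$ for any $n$ and $D$. Then both*
$$N_k(\mathcal E)\qquad\text{and}\qquad N_k(\mathcal E)\big/|\mathrm{Pic}^0_X(\mathbb F_{q^k})|$$
*are of Lefschetz type. In particular, $\exp\sum_k N_k(\mathcal E)t^k/k$ is a rational function.*

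**Theorem B.** *Let $G\subset\mathrm{SL}_n$ be a connected semisimple group acting irreducibly. Let $\mathcal E$ consist of the members of $\mathcal E(\mathfrak R)$, or of $\mathcal E(n,D)$, for which the Zariski closure of the monodromy is conjugate to $G$. Then $N_k(\mathcal E)$ is of Lefschetz type.*

This covers, for example, Zariski-dense local systems with group $\mathrm{Sp}_{2m}$, $G_2$ or $E_8$.

Write $a_x(W)=\dim W-\dim W^{I_x}+\mathrm{Sw}_x(W)$ for the Artin conductor, and define $\delta$ by
$$2\delta=2+(2g-2)n^2+\sum_{x\in\bar S}a_x(R_x\otimes R_x^\vee).$$
For tame $\mathfrak R$, the number $2\delta$ is the expected dimension of the corresponding character variety.

**Theorem C.** *For every $\mathfrak R$ there is $c\in\{0,1\}$ such that*
$$N_k(\mathcal E(\mathfrak R))=c\,q^{k\delta}+O(q^{k(\delta-1/2)}).$$

The resulting upper bound is sharp, since $c=1$ when $S=\emptyset$ and $g\ge2$ [Y1].

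Unlike the earlier work, our proof gives no closed formula. We do not determine when $c=1$. Nor do we address Deligne's further conjectures relating the $\alpha$ and $m_\alpha$ to the cohomology of a moduli space.

### Method

Earlier proofs evaluate a trace formula exactly. We only approximate it. Inside the whole automorphic spectrum, the representations we want to count are characterized by the sizes of the zeros and poles of a few $L$-functions. The coefficients of these $L$-functions are Hecke eigenvalues.

We construct integer polynomials in these coefficients that approximate the desired spectral projector to within $O(q^{-kM})$, for any $M$. Their truncated traces are weighted point counts on schemes independent of $k$. Hence the zeta function is meromorphic on $\mathbb C$, and a theorem of Borel shows that it is rational.

The last step is modelled on Dwork's proof [Dw]. Viewing Hecke operators as kernels independent of $k$ follows [Ko, §2]. Sorting the spectrum by poles of $L$-functions is in the spirit of Langlands' "beyond endoscopy".

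### Conventions and standard facts

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Weights and absolute values refer to it. Put $Q=q^k$, and let $X_k,U_k$ be the curves over $\mathbb F_Q$. A closed point $x$ of $X_k$ has residue field of size $q_x=Q^{\deg x}$ and geometric Frobenius $\mathrm{Fr}_x$. We write $\langle w\rangle$ for the twist by the character $\mathrm{Fr}_x\mapsto q_x^{w/2}$. **Implied constants never depend on $k$ or on the varying local system.**

After adding a point with trivial monodromy, we may assume $S\ne\emptyset$. Let $j:\bar U\to\bar X$ be the inclusion. For a lisse sheaf $\mathcal V$, put $h^0(\mathcal V)=\dim H^0(\bar U,\mathcal V)$. The Grothendieck–Ogg–Shafarevich formula gives
$$\chi(\mathcal V):=\chi(\bar X,j_*\mathcal V)=(2-2g)\operatorname{rk}\mathcal V-\sum_{x\in\bar S}a_x(\mathcal V).\tag{1}$$
For a lisse Weil sheaf on the affine curve $U_k$,
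$$L(\mathcal V,t):=\prod_{x\in|U_k|}\det(1-t^{\deg x}\mathrm{Fr}_x\mid\mathcal V)^{-1}=\frac{\det(1-t\,\mathrm{Fr}^k\mid H^1_c(\bar U,\mathcal V))}{\det(1-t\,\mathrm{Fr}^k\mid H^2_c(\bar U,\mathcal V))}.\tag{2}$$

**(W)** (Deligne [D1, 1.8.1, 3.2.3, 3.4.1].) If $\mathcal V$ is pure of weight $w$, it is geometrically semisimple. The space $H^2_c$ has dimension $h^0(\mathcal V)$ and weight $w+2$. The space $H^1_c$ surjects onto $H^1(\bar X,j_*\mathcal V)$, which is pure of weight $w+1$. The kernel has weights at most $w$.

**(L)** (Lafforgue [L2, VI.9, VI.10, VII.5, VII.6].) Unitary cuspidal representations of $\mathrm{GL}_m$ over $\mathbb F_Q(X)$ that are unramified on $U_k$ correspond bijectively to irreducible lisse Weil sheaves of rank $m$ on $U_k$ that are pure of weight $0$. The bijection matches Satake parameters with Frobenius eigenvalues and preserves conductors. The local components of these representations are tempered. An irreducible lisse sheaf with determinant of finite order is pure of weight $0$, and its Frobenius eigenvalues are Weil numbers.

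An irreducible local system on $\bar U$ is fixed by $\mathrm{Fr}^{*k}$ exactly when it extends to a Weil sheaf on $U_k$. By Schur's lemma, the extensions form a torsor under the characters $\mathrm{Fr}_x\mapsto\lambda^{\deg x}$. Some extension is a lisse étale sheaf with determinant of finite order [D1, 1.3.4, 1.3.14].

## 2. Approximable sequences

Call a complex sequence $(a_k)$ *approximable* if for every $M$ there is a Weil sequence $(a'_k)$ with $a_k=a'_k+O(q^{-kM})$. Approximable sequences form a ring, and this ring is closed under approximation in the same sense.

If $\omega$ is a Weil number with $|\omega|>1$, then $(\omega^k-1)^{-1}=\sum_{i\ge1}\omega^{-ik}$ is approximable. Hence so are
$$|\mathrm{GL}_\nu(\mathbb F_{q^k})|^{-1}\qquad\text{and}\qquad|\mathrm{Pic}^0_X(\mathbb F_{q^k})|^{-1}.$$

We use Borel's theorem [Bo]: if the Taylor series of a function meromorphic on $\mathbb C$ has integer coefficients, then the function is rational.

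**Lemma 2.1.** *Let $(a_k)$ be approximable.*

*(a) If $ca_k\in\mathbb Z$ for all $k$ and a fixed integer $c\ge1$, then $(a_k)$ agrees for large $k$ with a sequence of Lefschetz type.*

*(b) If $a_k$ is the number of fixed points of the $k$-th power of a permutation of a set, then $(a_k)$ is of Lefschetz type.*

*Proof.* (a) Put $A(t)=\sum_{k\ge1}a_kt^k$. If $a_k=\sum m_\alpha\alpha^k+O(q^{-kM})$, then $A(t)-\sum m_\alpha\alpha t/(1-\alpha t)$ converges for $|t|<q^M$. So $A$ is meromorphic on $\mathbb C$. Each of its principal parts is that of some $m_\alpha\alpha t/(1-\alpha t)$, with $m_\alpha\in\mathbb Z$ and $\alpha$ a Weil number. By Borel's theorem $cA$ is rational, so
$$A(t)=P(t)+\sum m_\alpha\frac{\alpha t}{1-\alpha t}$$
with a finite sum and a polynomial $P$. By Fatou's lemma, a rational function in $\mathbb Z[[t]]$ has a denominator in $1+t\mathbb Z[t]$. Hence the $\alpha$ are algebraic integers.

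(b) The series $\zeta(t)=\exp\sum a_kt^k/k$ is the product of $(1-t^{|O|})^{-1}$ over the finite orbits $O$, so it lies in $\mathbb Z[[t]]$. By (a), it equals $e^{P_1(t)}\prod(1-\alpha t)^{-m_\alpha}$, where $P_1$ is a polynomial with $tP_1'=P$. By Borel's theorem $\zeta$ is rational, which forces $P=0$. ∎

## 3. The count as a trace

Fix $n$ and $D$. Let $\Sigma_k$ be the set of isomorphism classes of semisimple lisse Weil sheaves of rank $n$ on $U_k$, of conductor at most $D$, that have the form
$$\sigma=\bigoplus_{w\in\mathbb Z,\ |w|<n}\sigma_w\langle w\rangle,\qquad \sigma_w\text{ pure of weight }0,\quad\sigma_w\cong\sigma_{-w}.\tag{3}$$
Put $\Sigma=\bigsqcup_k\Sigma_k$, and regard $Q$ as a function on $\Sigma$. For a Frobenius-stable subset $\mathcal E\subset\mathcal E(n,D)$, let $\Sigma(\mathcal E)$ be the set of $\sigma\in\Sigma$ whose restriction $\bar\sigma$ to $\bar U$ lies in $\mathcal E$.

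Let $F=\mathbb F_Q(X)$, with adeles $\mathbb A$ and integral adeles $\mathbb O$. Let $K\subset\mathrm{GL}_n(\mathbb O)$ consist of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $D$. Then $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(\mathbb A)/K$ classifies pairs $(E,s)$, where $E$ is a vector bundle of rank $n$ on $X_k$ and $s:E\to\mathcal O_D$ is a surjection.

Choose an idele $a$ of degree one and put
$$\mathcal H=L^2\big(\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(\mathbb A)/a^{\mathbb Z}\big)^K.$$
The group $\mu_n$ acts on $\mathcal H$, with $z$ acting as multiplication by $z^{\deg\det}$. The space of invariants $\mathcal H^0$ is identified with the $L^2$-space on pairs of degree zero.

Let $\mathcal T_k$ be the tensor product of the spherical Hecke algebras at the points of $U_k$. For $T\in\mathcal T_k$, let $\widehat T(\sigma)$ be its Satake transform evaluated at the Frobenius eigenvalues of $\sigma$.

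Let $\Omega$ be the stack over $\mathbb F_q$ of pairs $(E,s)$ with
$$\deg E=0,\qquad\mu_{\max}(E)\le n(2g+\deg D).$$
These bundles form a bounded family. Choose a line bundle $\mathcal L$ on $X$ such that every $E\otimes\mathcal L$ is globally generated with vanishing $H^1$. Adding a basis of $H^0(E\otimes\mathcal L)$ gives $\Omega=[Z/\mathrm{GL}_\nu]$, with $Z$ a scheme of finite type over $\mathbb F_q$.

Let $\Omega_k$ be the set of isomorphism classes in $\Omega(\mathbb F_Q)$. A class $y$ has $|\mathrm{GL}_\nu(\mathbb F_Q)|/|\mathrm{Aut}(y)|$ preimages in $Z(\mathbb F_Q)$. In particular, $|\Omega_k|=O(Q^{\dim Z})$. Let $1_\Omega$ be the orthogonal projector of $\mathcal H$ onto the functions in $\mathcal H^0$ supported on $\Omega_k$.

**Lemma 3.1** (Harder [Ha]). *Every cusp form in $\mathcal H^0$ is supported on $\Omega_k$.*

*Proof.* We recall the argument, since we need it uniformly in $k$. Suppose $\gamma\in\mathrm{GL}_n(\mathbb A)$ represents a pair of degree zero outside $\Omega_k$. Some step $E'$ of the Harder–Narasimhan filtration of $E$ then satisfies
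$$\mu_{\min}(E')-\mu_{\max}(E/E')>2g+\deg D.$$
By Serre duality, $H^1(X_k,\mathcal Hom(E/E',E')(-D))=0$.

Let $\mathcal N$ be the unipotent radical of the parabolic subgroup fixing the generic fibre of $E'$. The vanishing implies $\mathcal N(\mathbb A)=\mathcal N(F)\,(\mathcal N(\mathbb A)\cap\gamma K\gamma^{-1})$. So the value of a form at $\gamma$ equals the value there of its constant term along $\mathcal N$. For a cusp form this is zero. ∎

**Proposition 3.2.** *Let $\mathcal E\subset\mathcal E(n,D)$ be Frobenius-stable. Then $N_k(\mathcal E)$ is finite, and for every $T\in\mathcal T_k$,*
$$\big|N_k(\mathcal E)-\mathrm{Tr}(1_\Omega T1_\Omega)\big|\le|\Omega_k|\,\sup_{\sigma\in\Sigma_k}\big|\widehat T(\sigma)-1_{\Sigma(\mathcal E)}(\sigma)\big|.$$

*Proof.* By the spectral decomposition ([MW2, VI.2], [L1, VI.1]), the automorphic $L^2$-space is a sum of direct integrals of representations $\Pi$ induced from unitary discrete representations of Levi subgroups. By [MW1], each discrete representation of a general linear group is a quotient of
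$$\rho|\cdot|^{(d-1)/2}\times\rho|\cdot|^{(d-3)/2}\times\dots\times\rho|\cdot|^{(1-d)/2},$$
with $\rho$ unitary cuspidal. Thus $\Pi$ is a subquotient of some $\rho_1|\cdot|^{s_1}\times\dots\times\rho_r|\cdot|^{s_r}$ made of such segments.

Suppose $\Pi^K\ne0$. The restriction of this induced representation to $\mathrm{GL}_n(\mathbb O)$ does not depend on the $s_i$. So $\rho_1\times\dots\times\rho_r$ has a nonzero $K$-fixed vector. Its local components are induced from tempered representations, so they are irreducible and generic.

The newform theorem [JPS] says that such a representation has $K$-fixed vectors exactly when its conductor is at most $D$. They form a line when the conductor equals $D$. Hence the conductors of the $\rho_i$ add up to at most $D$. By (L), there is $\sigma_\Pi\in\Sigma_k$ such that every $T$ acts on $\Pi^K$ by $\widehat T(\sigma_\Pi)$. If $\sigma_\Pi$ is irreducible, then $\Pi$ is cuspidal, and it occurs with multiplicity one [Sh].

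Let $P$ be the orthogonal projector onto the sum of the lines $\Pi^K$ with $\sigma_\Pi\in\Sigma(\mathcal E)$. By the spectral decomposition, the operator norm $\|T-P\|$ is at most the supremum in the statement. Since $1_\Omega$ has rank $|\Omega_k|$, it remains to show that $\mathrm{Tr}(1_\Omega P1_\Omega)=N_k(\mathcal E)$.

The weight-zero extensions of a fixed point of $\mathrm{Fr}^{*k}$ in $\mathcal E$ form a torsor under the circle $|\lambda|=1$. Twisting by $\lambda$ multiplies the value of the central character at $a$ by $\lambda^{\pm n}$. So exactly $n$ of these extensions occur in $\mathcal H$. The group $\mu_n$ permutes the corresponding $n$ lines simply transitively, so their sum meets $\mathcal H^0$ in a line.

Therefore $P$ preserves $\mathcal H^0$, and $P\mathcal H^0$ has dimension $N_k(\mathcal E)$. By Lemma 3.1 this space lies in the image of $1_\Omega$, which proves the claim. ∎

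## 4. Traces of Hecke operators

A *test pair* $(V,\mathcal F)$ consists of:

- an algebraic representation $V$ of $\mathrm{GL}_n$ on which each scalar $z$ acts by $z^{\deg V}$, for some integer $\deg V$;
- a lisse sheaf $\mathcal F$ on $U$ whose Frobenius eigenvalues are Weil numbers of weight $0$.

Define functions $b_{V,\mathcal F,d}$ on $\Sigma$ by
$$L(V(\sigma)\otimes\mathcal F,t)=\sum_{d\ge0}b_{V,\mathcal F,d}(\sigma)\,t^d.$$
Let $\mathcal A$ be the ring of functions on $\Sigma$ spanned over $\mathbb Z[Q^{\pm1/2}]$ by the products
$$\prod_{i=1}^r b_{V_i,\mathcal F_i,d_i}\qquad\text{with}\quad\sum_i d_i\deg V_i=0.\tag{4}$$

The Euler product shows that each element of $\mathcal A$ is $O(Q^C)$ for some $C$. By (3), the eigenvalues of $\mathrm{Fr}_x$ on $\sigma$ are stable under $z\mapsto1/\bar z$. Hence
$$\overline{b_{V,\mathcal F,d}}=b_{V^\vee,\mathcal F^\vee,d}.\tag{5}$$

**Proposition 4.1.** *For every $f\in\mathcal A$ there are $T_k\in\mathcal T_k$, with $\widehat T_k=f$ on $\Sigma_k$, such that the sequence $\mathrm{Tr}(1_\Omega T_k1_\Omega)$ is approximable.*

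*Proof.* We may assume that $f$ is a product (4).

*Step 1: one Euler factor.* Let $T_{x,\mu}$ be the Hecke operator that sums over modifications at $x$ of relative position $\mu$. The character of the irreducible representation $V_\lambda$ is the Satake transform of a finite sum
$$\sum_{|\mu|=|\lambda|}c_{\lambda\mu}(q_x^{1/2})\,T_{x,\mu}.$$
The $c_{\lambda\mu}$ are Laurent polynomials over $\mathbb Z$ that do not depend on the local field [Ma, III.6, V.3].

For a test pair, write $\mathrm{Sym}^m(V\otimes\mathcal F)=\bigoplus_\lambda V_\lambda\otimes\mathcal F_{m,\lambda}$. Each $\mathcal F_{m,\lambda}$ is a sum of Schur functors of $\mathcal F$. The coefficient of $t^{m\deg x}$ in the Euler factor at $x$ is then the Satake transform of
$$\sum_{|\mu|=m\deg V}\mathrm{str}(\mathrm{Fr}_x\mid\mathcal G_{m,\mu})\,T_{x,\mu}.$$
Here $\mathcal G_{m,\mu}$ is a $\mathbb Z/2$-graded sum of sheaves $\mathcal F_{m,\lambda}\langle w\rangle$, and $\mathrm{str}$ is the supertrace. These sheaves are defined on $U$ and do not depend on $k$.

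*Step 2: the Euler product.* Let $c=(m_c,\mu_c)$ run over the finitely many pairs occurring above with $1\le m_c\le d$, and write $\mathcal G_c=\mathcal G_{m_c,\mu_c}$. Expanding the product shows that $b_{V,\mathcal F,d}$ is the Satake transform of
$$\sum_{\mathbf e}\ \sum_{(\Delta_c)}\ \prod_c\prod_{x\in\Delta_c}\mathrm{str}(\mathrm{Fr}_x\mid\mathcal G_c)\,T_{x,\mu_c}.\tag{6}$$
Here $\mathbf e=(e_c)$ runs over tuples of nonnegative integers with $\sum e_cm_c=d$. The $\Delta_c$ are pairwise disjoint reduced effective divisors on $U_k$ of degrees $e_c$. Such tuples of divisors are the $\mathbb F_Q$-points of
$$C_{\mathbf e}=\big(U^{\sum e_c}\setminus\text{diagonals}\big)\Big/\prod_c\mathfrak S_{e_c}.$$

The symmetric groups act freely. So the graded sheaf $\boxtimes_c\,\mathcal G_c^{\boxtimes e_c}$, with the Koszul sign rule, descends to a graded mixed sheaf $\mathcal G_{\mathbf e}$ on $C_{\mathbf e}$. Frobenius permutes cyclically the tensor factors lying over a closed point. The supertrace of such a cyclic map is the supertrace of the composite around the cycle. Hence the trace function of $\mathcal G_{\mathbf e}$ is exactly the scalar coefficient in (6).

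*Step 3: the trace.* Let $T_k$ be the product of the operators (6) for the $r$ factors of $f$. By linearity, fix one tuple $\mathbf e_i$ for each factor. The resulting operator is a weighted sum over chains of modifications
$$y_0\dashrightarrow y_1\dashrightarrow\dots\dashrightarrow y_r.$$
Each modification takes place on $U_k$, so it carries the surjection $s$ along. By (4), $y_r$ has the same degree as $y_0$. The trace of the compression by $1_\Omega$ is the weighted number of chains with $y_0\in\Omega_k$ and $y_r\cong y_0$.

Consider the following data: a point of $Z$, giving $y_0$; a point of each $C_{\mathbf e_i}$; a chain with the prescribed relative positions at these divisors; and an isomorphism $y_r\cong y_0$. At each step the modifications form a constructible subset of a relative Quot scheme, which we cut into locally closed pieces. The isomorphisms form a scheme of finite type. So these data are the $\mathbb F_Q$-points of a scheme $W$ of finite type over $\mathbb F_q$, independent of $k$.

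Let $\mathcal G$ be the tensor product of the pullbacks to $W$ of the $\mathcal G_{\mathbf e_i}$. A chain with $y_r\cong y_0$ admits $|\mathrm{Aut}(y_0)|$ isomorphisms, and $y_0$ has $|\mathrm{GL}_\nu(\mathbb F_Q)|/|\mathrm{Aut}(y_0)|$ preimages in $Z(\mathbb F_Q)$. The trace therefore equals
$$\frac1{|\mathrm{GL}_\nu(\mathbb F_Q)|}\sum_{w\in W(\mathbb F_Q)}\mathrm{str}(\mathrm{Fr}_w\mid\mathcal G).$$
By Grothendieck's trace formula and [D1, 3.3.4], the sum is a Weil sequence. The prefactor is approximable. ∎

Let $\widehat{\mathcal A}$ be the set of functions $f$ on $\Sigma$ such that, for every $M$, some $f_M\in\mathcal A$ satisfies $f=f_M+O(Q^{-M})$ on $\Sigma$. Since elements of $\mathcal A$ grow at most polynomially in $Q$, this set is a ring. It is closed under approximation in the same sense.

Call $Y\subset\Sigma$ *detectable* if $1_Y\in\widehat{\mathcal A}$. Detectable sets are closed under complements, finite intersections and finite unions.

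**Corollary 4.2.** *If $\Sigma(\mathcal E)$ is detectable, then $N_k(\mathcal E)$ is of Lefschetz type.*

*Proof.* By Propositions 3.2 and 4.1, for every $M$ the sequence $N_k(\mathcal E)$ is within $O(Q^{\dim Z-M})$ of an approximable sequence. So it is approximable, and Lemma 2.1(b) applies. ∎

## 5. Detecting weights

The next lemma is the key step. It produces idempotents without introducing denominators.

**Lemma 5.1.** *Let $Y$ be detectable, $(V,\mathcal F)$ a test pair and $w\in\mathbb Z$. Fix a sign and put $\phi(\sigma,t)=L(V(\sigma)\otimes\mathcal F,Q^{-w/2}t)^{\pm1}$. Suppose there is $B$ such that every $\sigma\in Y$ admits a factorization*
$$\phi(\sigma,t)=\prod_{i=1}^{h(\sigma)}(1-u_it)\,\prod_i(1-v_it)^{\epsilon_i},\qquad|u_i|=1,\quad|v_i|\le Q^{-1/2},\quad\epsilon_i=\pm1,$$
*with at most $B$ factors. Then every level set of $h$ in $Y$ is detectable.*

*Proof.* Write $\phi=\sum\phi_dt^d$. The function $\phi_d$ is a $\mathbb Z[Q^{\pm1/2}]$-combination of products $\prod b_{V,\mathcal F,d_i}$ with $\sum d_i=d$. By (5), $|\phi_d|^2\in\mathcal A$.

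On $Y$ we have $\phi_d=(-1)^de_d(u)+O(Q^{-1/2})$ for $d\le B$, where $e_d$ is the elementary symmetric function. Now $e_d(u)=0$ for $d>h$, while $|e_h(u)|=1$. So for $0\le r\le B$, the function
$$f=1_Y\prod_{d=r+1}^{B}\big(1-|\phi_d|^2\big)\in\widehat{\mathcal A}$$
satisfies $f=1_{Y_r}+O(Q^{-1/2})$, where $Y_r=\{\sigma\in Y:h(\sigma)\le r\}$. It follows that
$$1-(1-f^M)^M=1_{Y_r}+O(Q^{-M/2})$$
for every $M\ge1$. Hence each $Y_r$ is detectable, and so are their successive differences. ∎

In our applications the bound $B$ always exists. For $\sigma\in\Sigma$, the ramification breaks of $\sigma$ are at most $\deg D$. So for a fixed test pair, the Swan conductors of $V(\sigma)\otimes\mathcal F$ are bounded. By the Grothendieck–Ogg–Shafarevich formula, so are the dimensions of the spaces in (2).

**Proposition 5.2.** *Let $(V,\mathcal F)$ be a test pair. The following sets are detectable:*

*(a) the set $\Sigma^0$ of all $\sigma$ that are pure of weight $0$;*

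*(b) each level set of $h^0(V(\sigma)\otimes\mathcal F)$ in $\Sigma^0$;*

*(c) each level set of $\chi(V(\sigma)\otimes\mathcal F)$ in $\{\sigma\in\Sigma^0:h^0(V(\sigma)\otimes\mathcal F)=0\}$.*

*Proof.* In each case we apply Lemma 5.1, using (2) and (W).

(a) Let $\Sigma^w$ be the set of $\sigma$ with $\sigma_u=0$ for $|u|>w$. Then $\Sigma^{n-1}=\Sigma$. Suppose $\Sigma^w$ is detectable and $w\ge1$.

For $\sigma\in\Sigma^w$, the sheaf $\sigma\otimes\sigma^\vee$ is a sum of pure sheaves of integer weights at most $2w$. Its part of weight $2w$ is $(\sigma_w\otimes\sigma_w^\vee)\langle2w\rangle$. Hence $H^2_c$ has exactly $h=h^0(\sigma_w\otimes\sigma_w^\vee)$ eigenvalues of absolute value $Q^{w+1}$. All other eigenvalues on $H^2_c$ and $H^1_c$ have absolute value at most $Q^{w+1/2}$.

Apply the lemma to $L(\sigma\otimes\sigma^\vee,Q^{-w-1}t)^{-1}$. The level set $h=0$ is $\Sigma^{w-1}$. Descending induction proves (a).

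(b) Apply the lemma to $L(V(\sigma)\otimes\mathcal F,Q^{-1}t)^{-1}$ on $\Sigma^0$. Here $h=\dim H^2_c=h^0$.

(c) On this set $H^2_c=0$. Apply the lemma to $L(V(\sigma)\otimes\mathcal F,Q^{-1/2}t)$. Here $h=\dim H^1(\bar X,j_*(V(\sigma)\otimes\mathcal F))=-\chi$. ∎

Let $\mathrm{ad}\,\sigma$ be the trace-zero part of $\sigma\otimes\sigma^\vee$. Pure sheaves are geometrically semisimple, so the geometrically irreducible members of $\Sigma$ form the set
$$\Sigma^{\mathrm{irr}}=\{\sigma\in\Sigma^0:h^0(\mathrm{ad}\,\sigma)=0\}.$$
This set is detectable. So are the level sets in it of $\chi(\sigma\otimes\sigma^\vee)=\chi(\mathrm{ad}\,\sigma)+2-2g$.

## 6. Local monodromy and the proof of Theorem A

Euler characteristics determine local monodromy, even when it is wild. This is why we need no Hecke operators at $S$. The inequality below is of the same kind as the conductor inequalities of Bushnell and Henniart.

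**Lemma 6.1.** *Let $\sigma,\tau$ be local systems of rank $n$ on $\bar U$ with quasi-unipotent local monodromy. Then*
$$\chi(\sigma\otimes\sigma^\vee)+\chi(\tau\otimes\tau^\vee)-2\chi(\sigma\otimes\tau^\vee)\ge0,$$
*with equality if and only if $\sigma|_{I_x}\cong\tau|_{I_x}$ for every $x\in\bar S$.*

*Proof.* A quasi-unipotent representation $W$ of $I_x$ is a sum of representations $\rho\otimes J_m$. Here $\rho$ is irreducible with finite image, and $J_m$ is a unipotent Jordan block of size $m$. Let $c_{\rho,i}(W)$ be the number of summands $\rho\otimes J_m$ with $m\ge i$. These numbers determine $W$.

The space $\mathrm{Hom}(\rho\otimes J_m,\rho'\otimes J_{m'})$ has dimension $\min(m,m')$ if $\rho\cong\rho'$, and is zero otherwise. Hence
$$\langle W,W'\rangle_{x,0}:=\dim\mathrm{Hom}_{I_x}(W,W')=\sum_{\rho,\,i\ge1}c_{\rho,i}(W)\,c_{\rho,i}(W').$$
This is a positive definite form on the free abelian group generated by the $\rho\otimes J_m$.

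For $s>0$, the ramification group $I_x^s$ in the upper numbering acts through a finite quotient. So $\langle W,W'\rangle_{x,s}=\dim\mathrm{Hom}_{I_x^s}(W,W')$ is symmetric and positive semidefinite. Recall that
$$\mathrm{Sw}_x(W)=\int_0^\infty\big(\dim W-\dim W^{I_x^s}\big)\,ds.$$
Substitute this in (1). The terms involving only the rank cancel, and the expression in the lemma becomes
$$\sum_{x\in\bar S}\Big(\langle\sigma-\tau,\sigma-\tau\rangle_{x,0}+\int_0^\infty\langle\sigma-\tau,\sigma-\tau\rangle_{x,s}\,ds\Big).$$
Both assertions follow. ∎

By Grothendieck's local monodromy theorem, the lemma applies to all lisse Weil sheaves.

**Proposition 6.2.** *The set $\Sigma(\mathcal E(n,D))$ is detectable. If $\mathfrak R$ has rank $n$ and conductor $D$, then $\Sigma(\mathcal E(\mathfrak R))$ is detectable.*

*Proof.* A sheaf $\sigma\in\Sigma^{\mathrm{irr}}$ has conductor at most $D$. By (1), equality holds exactly when $\chi(\sigma)=(2-2g)n-\deg D$. Where $h^0(\sigma)=0$, this condition is detectable by Proposition 5.2. Where $h^0(\sigma)>0$, the local system $\bar\sigma$ is trivial, so the condition holds everywhere or nowhere. This proves the first assertion.

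If $\mathcal E(\mathfrak R)$ has no periodic point, then $\Sigma(\mathcal E(\mathfrak R))$ is empty. Otherwise, choose a member fixed by some $\mathrm{Fr}^{*m}$, and extend it to a sheaf $\tau$ on $U_m$ with determinant of finite order. Let $\mathcal F$ be the direct image of $\tau^\vee$ under $U_m\to U$. By (L), the standard representation and $\mathcal F$ form a test pair.

On $\bar U$, the sheaf $\mathcal F^\vee$ is the sum of $m$ Frobenius translates of $\bar\tau$. All of them lie in $\mathcal E(\mathfrak R)$. By (1), $\chi(\sigma\otimes\mathcal F)=m\,\chi(\bar\sigma\otimes\bar\tau^\vee)$ and $\chi(\tau\otimes\tau^\vee)=2-2\delta$.

Let $\sigma\in\Sigma^{\mathrm{irr}}$. If $h^0(\sigma\otimes\mathcal F)>0$, then $\bar\sigma$ is a translate of $\bar\tau$, so it lies in $\mathcal E(\mathfrak R)$. If $h^0(\sigma\otimes\mathcal F)=0$, then (1) and Lemma 6.1 show that $\bar\sigma\in\mathcal E(\mathfrak R)$ exactly when
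$$\chi(\sigma\otimes\sigma^\vee)=2-2\delta\qquad\text{and}\qquad\chi(\sigma\otimes\mathcal F)=m(2-2\delta).$$
All these conditions are detectable by Proposition 5.2. ∎

*Proof of Theorem A.* The conductor of $\mathfrak R$ is Frobenius-invariant, so it is a divisor on $X$. Proposition 6.2 and Corollary 4.2 show that $N_k=N_k(\mathcal E)$ is of Lefschetz type.

Put $h_k=|\mathrm{Pic}^0_X(\mathbb F_Q)|$. By class field theory, the rank-one local systems on $\bar X$ fixed by $\mathrm{Fr}^{*k}$ form a group dual to $\mathrm{Pic}^0_X(\mathbb F_Q)$. This group acts by tensor product on the fixed points of $\mathrm{Fr}^{*k}$ in $\mathcal E$. Taking determinants shows that every stabilizer is killed by $n$, so its order divides $n^{2g}$. Thus $n^{2g}N_k/h_k\in\mathbb Z$.

The sequence $N_k/h_k$ is approximable. By Lemma 2.1(a), there is a sequence $(N'_k)$ of Lefschetz type with $N_k=h_kN'_k$ for large $k$. Both sides are Weil sequences. By the Vandermonde determinant, they agree for all $k\ge1$. ∎

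## 7. Monodromy groups

Enumerate the irreducible algebraic representations of $\mathrm{GL}_n$ as $V_1,V_2,\dots$. The *dimension datum* of a subgroup $H$ is the sequence $(\dim V_i^H)_i$. Larsen and Pink [LP, Theorem 2] proved that two connected semisimple subgroups that act irreducibly and have the same dimension datum are conjugate.

We need a finite version that allows disconnected groups. Statements of this kind are due to Larsen [La] and to An, Yu and Yu [AYY]. We include a proof.

**Lemma 7.1.** *For $G$ as in Theorem B there is an integer $b$ with the following property. Every reductive subgroup $H\subset\mathrm{GL}_n$ with $\dim V_i^H=\dim V_i^G$ for all $i\le b$ is conjugate to $G$.*

*Proof.* Passing to maximal compact subgroups, we work with closed subgroups of $\mathrm U(n)$. Let $C$ be the compact form of $G$.

First suppose that $H$ has the same full dimension datum as $C$. Let $\mu_H$ be the symmetric measure on the diagonal torus that describes the eigenvalues of a Haar-random element of $H$. By the Peter–Weyl theorem, $\mu_H=\mu_C$. Near the identity, $\mu_H=\mu_{H^\circ}/[H:H^\circ]$.

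By Weyl's integration formula, $\mu_C$ and $\mu_{H^\circ}$ are finite sums of measures with real-analytic densities on connected subtori. Haar measures on distinct subtori are mutually singular. So such a sum is determined by its restriction to a neighbourhood of the identity. Therefore $\mu_C=\mu_{H^\circ}/[H:H^\circ]$ everywhere, and comparing total masses shows that $H$ is connected.

The dimension datum also shows that $H$ acts irreducibly and has trivial determinant. So $H$ is semisimple, and it is conjugate to $C$ by [LP].

Now suppose the lemma fails. For each $b$, choose $H_b$ not conjugate to $C$ whose dimension datum agrees with that of $C$ in the first $b$ places. Along a subsequence, $H_b$ converges in the Hausdorff metric to a closed subgroup $H$. Any weak limit of the Haar measures of the $H_b$ is supported on $H$ and is $H$-invariant. So $H$ has the dimension datum of $C$, and we may assume $H=C$.

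Every closed subgroup in a sufficiently small neighbourhood of $C$ is conjugate into $C$ [MZ]. So we may assume $H_b\subsetneq C$. Every irreducible representation of $C$ occurs in some $V_i$. Hence any fixed representation $W$ of $C$ satisfies $W^{H_b}=W^C$ for large $b$.

Take $W=\mathrm{End}(\mathrm{Lie}\,C\otimes\mathbb C)$. This shows that $\mathrm{Lie}\,H_b$ is an ideal of $\mathrm{Lie}\,C$, and it is proper because $C$ is connected. Along a subsequence, $H_b$ therefore has finite image in a fixed simple quotient $C'$ of $C$.

By Jordan's theorem, the irreducible representations of finite subgroups of $C'$ have dimension at most some constant $J$. Take $W=\mathrm{End}(W')$, where $W'$ is an irreducible representation of $C'$ of dimension greater than $J$. Then $H_b$ acts irreducibly on $W'$ for large $b$, a contradiction. ∎

*Proof of Theorem B.* For $\sigma\in\Sigma^{\mathrm{irr}}$, the geometric monodromy group $H$ is reductive, and $\dim V_i^H=h^0(V_i(\sigma))$. By Lemma 7.1 and Proposition 5.2(b), the condition that $H$ is conjugate to $G$ is detectable. Now apply Proposition 6.2 and Corollary 4.2. ∎

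## 8. The leading term

We prove Theorem C by writing an invertible $N_k\times N_k$ matrix as a sum of matrices of controlled rank. Near-orthogonality of trace functions has been used before to bound the number of sheaves [FKM]. Here the functional equation gives exact orthogonality.

Write $N_k=N_k(\mathcal E(\mathfrak R))$, and assume it is not identically zero. For $\sigma\in\mathcal E(\mathfrak R)$ we have $2\delta=\dim H^1(\bar X,j_*(\sigma\otimes\sigma^\vee))$. This space is symplectic, so $\delta$ is a nonnegative integer.

Fix $k$. For each fixed point of $\mathrm{Fr}^{*k}$, choose an extension to $U_k$ with determinant of finite order. Let $\mathcal S$ be the set of these sheaves. For $\sigma,\tau\in\mathcal S$ we have $\chi(\sigma\otimes\tau^\vee)=2-2\delta$. If $\delta=0$, this is positive, which forces $\sigma=\tau$ and $N_k\le1$.

Assume $\delta\ge1$. Define matrices $\Gamma_d$ indexed by $\mathcal S\times\mathcal S$, with $\Gamma_{-1}=0$, by
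$$\sum_{d\ge0}\Gamma_d(\sigma,\tau)\,t^d=\prod_{x\in|X_k|}\det\big(1-t^{\deg x}\mathrm{Fr}_x\mid(\sigma\otimes\tau^\vee)^{I_x}\big)^{-1}.\tag{7}$$
Put
$$\varepsilon(\sigma,\tau)=\prod_i\det\big(-\mathrm{Fr}^k\mid H^i(\bar X,j_*(\sigma\otimes\tau^\vee))\big)^{(-1)^{i+1}}.$$
Call a function on $\mathcal S\times\mathcal S$ *split* if it has the form $u(\sigma)v(\tau)$.

**Lemma 8.1.** *The function $\varepsilon$ is split. For fixed $d\ge0$, the rank of $\Gamma_d$ is at most $Q^d+O(Q^{d-1/2})$.*

*Proof.* An irreducible representation of a local Weil group is determined, up to unramified twist, by any irreducible constituent of its restriction to inertia. All members of $\mathcal S$ have the same restriction to $I_x$. So the Frobenius-semisimplified Weil–Deligne representation of $\sigma$ at $x\in|X_k|$ has the form
$$\bigoplus_i\rho_{x,i}\otimes\eta_{x,i,\sigma},$$
where the $\rho_{x,i}$ do not depend on $\sigma$ and the $\eta_{x,i,\sigma}$ are unramified characters.

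By the product formula [Lau, 3.2.1.1], $\varepsilon$ is a constant times a product of local $\varepsilon$-factors. These are multiplicative in direct sums and unchanged by Frobenius semisimplification. Twisting a fixed representation by an unramified character $\eta$ multiplies its local factor by a fixed power of $\eta(\mathrm{Fr}_x)$. Apply this to $\rho_{x,i}\otimes\rho_{x,i'}^\vee$ and $\eta=\eta_{x,i,\sigma}\eta_{x,i',\tau}^{-1}$. It follows that $\varepsilon$ is split.

Similarly, the eigenvalues of $\mathrm{Fr}_x$ on $(\sigma\otimes\tau^\vee)^{I_x}$ are given by at most $n^2$ split functions. Expand (7) as a sum over effective divisors. Each divisor of degree $d$ contributes to $\Gamma_d$ a matrix of rank at most $n^{2d}$. A reduced divisor $\Delta\subset U_k$ contributes the split function
$$\prod_{x\in\Delta}\mathrm{tr}(\mathrm{Fr}_x\mid\sigma)\,\mathrm{tr}(\mathrm{Fr}_x\mid\tau^\vee),$$
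which has rank at most one. There are $Q^d+O(Q^{d-1/2})$ effective divisors of degree $d$. Only $O(Q^{d-1})$ of them are nonreduced or meet $S$. ∎

*Proof of Theorem C.* Still assuming $\delta\ge1$, consider the matrix
$$\Theta(\sigma,\tau)=\Gamma_\delta(\sigma,\tau)-Q^{2-\delta}\,\varepsilon(\sigma,\tau)\,\overline{\Gamma_{\delta-2}(\sigma,\tau)}.$$

If $\sigma\ne\tau$, then (7) is a polynomial of degree $e=2\delta-2$ with leading coefficient $\varepsilon$. Its inverse roots $\beta$ satisfy $\beta\bar\beta=Q$. Hence $\Gamma_d=\varepsilon\,Q^{d-e}\,\overline{\Gamma_{e-d}}$ at $(\sigma,\tau)$, and $\Theta(\sigma,\tau)=0$.

If $\sigma=\tau$, then (7) equals $P(t)/((1-t)(1-Qt))$, where $P$ has $2\delta$ inverse roots of absolute value $Q^{1/2}$. Hence $\Gamma_d(\sigma,\sigma)=Q^d+O(Q^{d-1/2})$ for fixed $d\ge0$, and $|\varepsilon(\sigma,\sigma)|=Q^{\delta-1}$. This gives $\Theta(\sigma,\sigma)=Q^\delta+O(Q^{\delta-1/2})$.

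So for large $k$, the matrix $\Theta$ is diagonal and invertible. By Lemma 8.1,
$$N_k=\operatorname{rank}\Theta\le\operatorname{rank}\Gamma_\delta+\operatorname{rank}\Gamma_{\delta-2}\le Q^\delta+O(Q^{\delta-1/2}).\tag{8}$$
As noted above, the resulting bound on $N_k$ also holds when $\delta=0$.

By Theorem A, write $N_k=\sum m_\alpha\alpha^k$ with distinct $\alpha$ and nonzero integers $m_\alpha$. Let $r=\max|\alpha|$. The Cesàro means of $(N_k/r^k)^2$ tend to $\sum_{|\alpha|=r}m_\alpha^2\ge1$. So (8) gives $r\le q^\delta$.

If $r<q^\delta$, then $r\le q^{\delta-1/2}$, and the theorem holds with $c=0$. If $r=q^\delta$, then (8) gives $\sum_{|\alpha|=r}m_\alpha^2\le1$. So exactly one $\alpha$ has absolute value $r$, and $m_\alpha=\pm1$. Since $N_k\ge0$, we have $m_\alpha(\alpha/r)^k\to1$. This forces $\alpha=q^\delta$ and $m_\alpha=1$, and the theorem holds with $c=1$. ∎
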